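\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\aA}{{\mathcal A}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\WW}{{\mathcal W}}
\newcommand{\nn}{{\mathbf n}}
\newcommand{\ttt}{{\mathbf t}}
\newcommand{\cc}{{\mathfrak c}}
\newcommand{\sE}{{\mathsf E}}
\newcommand{\sY}{{\mathsf Y}}
\newcommand{\Op}{\mathop{\rm Op}\nolimits}
\newcommand{\dist}{\mathop{\rm dist}\nolimits}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\theoremstyle{plain}
\newtheorem*{mta}{Theorem A}
\newtheorem*{mtb}{Theorem B}
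\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{condition}[theorem]{Condition}
\numberwithin{equation}{section}

\begin{document}
\title{Inertial manifolds for the 2D Navier--Stokes system in generic bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, in a Baire generic bounded planar domain, the Navier--Stokes system with the no-slip boundary condition has an inertial manifold for every viscosity and every square-integrable steady force. If an upper bound for the Grashof number is fixed, the same is true for an open and dense set of domains, which contains smooth ones. Genericity refers to uniformly small perturbations of the boundary, which may create holes. We first reduce the problem to a resolvent estimate at one high frequency. We then obtain that estimate by attaching to the boundary a thin network of channels, which closes up all rays with the same phase.
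\end{abstract}

\tableofcontents

\section{Introduction}
\label{s1}
A guiding idea in the study of dissipative PDE's is that their large-time dynamics is finite-dimensional. One form of it is the existence of an exponential attractor, that is, a semi-invariant set of finite dimension which attracts all trajectories exponentially fast. Such sets were introduced in~\cite{EFNT}, and Shirikyan and Zelik~\cite{SZ} constructed them for random dynamical systems. An exponential attractor is merely a compact set. It was devised as a substitute for the {\it inertial manifold\/} of Foias, Sell, and Temam~\cite{FST}, which has the same three properties and is, in addition, a Lipschitz manifold.

The problem that motivated both concepts is the Navier--Stokes system in a bounded domain $D\subset\R^2$:
\begin{align}
\dot u-\nu\Delta u+(u\cdot\nabla)u+\nabla p&=f(x),\quad \mathop{\rm div}u=0,\label{1.1}\\
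u\bigr|_{\p D}&=0.\label{1.2}
\end{align}
Here the construction of~\cite{FST} needs a gap in the Stokes spectrum for which $(\lambda_{n+1}-\lambda_n)/\sqrt{\lambda_n}$ exceeds a constant that grows with the Reynolds number. Truncated plane waves show that this ratio is bounded in any given domain. The method of spatial averaging~\cite{MPS} applies to hyperviscous versions of~\eqref{1.1} on the torus~\cite{Guo}, but not to the equation itself, and the early proofs based on the Kwak transform contain an error~\cite{KZ-Kwak}; see~\cite{Zel} for a survey. Very recently, Ingimarson, Kukavica, and Xu~\cite{IKX} constructed inertial manifolds for the Navier--Stokes system on the round sphere, whose spectrum consists of widely separated multiple eigenvalues. To our knowledge, no planar domain was known in which~\eqref{1.1},~\eqref{1.2} has an inertial manifold at all Reynolds numbers.

The aim of this paper is to show that a generic domain has this property. Let~$\mathfrak D$ be the set of non-empty bounded connected open subsets of~$\R^2$, with the topology generated by the sets
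\begin{equation}\label{1.3}
[K,U]=\{D\in\mathfrak D: K\subset D,\ \overline D\subset U\},\qquad \mbox{$K$ compact, $U$ open}.
\end{equation}
This is a Baire space. We denote by~$H$ the usual space of square-integrable solenoidal fields in~$D$ and by $S_t:H\to H$ the semigroup of~\eqref{1.1},~\eqref{1.2}.

\begin{mta}
There is a residual, and hence dense, set of domains $D\in\mathfrak D$ such that, for any $\nu>0$ and $f\in L^2(D,\R^2)$, problem~\eqref{1.1},~\eqref{1.2} has an inertial manifold. That is, there is a set $\MM\subset H$ that contains the global attractor and has the following properties.

\smallskip\noindent
{\sl Finite-dimensionality}. $\MM$ is a bi-Lipschitz image of an open subset of some~$\R^n$.

\smallskip\noindent
{\sl Semi-invariance}. $S_t(\MM)\subset\MM$ for $t\ge0$.

\smallskip\noindent
{\sl Exponential tracking}. There is $\lambda>0$ such that, for any~$u_0$ in a ball $B\subset H$, one can find $v_0\in\MM$ with
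$$
\|S_{t_0+t}u_0-S_tv_0\|\le Ce^{-\lambda t},\quad t\ge0,
$$
where $t_0$ and~$C$ do not depend on $u_0\in B$.
\end{mta}

Theorem~A is a consequence of the following result, which also covers domains with smooth boundary.

\begin{mtb}
For any $R>0$ there is an open dense set $\mathfrak D_R\subset\mathfrak D$ such that problem~\eqref{1.1},~\eqref{1.2} has an inertial manifold whenever $D\in\mathfrak D_R$ and $\|f\|\le R\nu^2$. In particular, smooth domains with this property are dense in~$\mathfrak D$.
\end{mtb}

Neither the equation nor the boundary condition is modified in these theorems. On the other hand, they say nothing about a domain prescribed in advance, such as the disc. The domains we construct have many small holes near the boundary, and we obtain no useful bound for $\dim\MM$.

\smallskip
Let us describe the idea of the proof. At a small wavelength~$h$, solutions of the linearised eigenvalue problem travel along straight rays. Advection by a field~$a$ multiplies their amplitude by $\exp(-\frac12\int a\cdot dx)$. This factor is not close to~$1$, but it is {\it positive\/}. If every ray were closed and came back with phase~$\pi$, the eigenvalue condition would read $1+(\mbox{positive number})=0$, whatever the size of~$a$. We design a non-local boundary condition with essentially this effect. It returns most rays along themselves. The remaining ones, including the glancing rays, are relayed to one small arc of the boundary, where their scattering is undone. We then realise this condition by ordinary no-slip walls. This is possible because, at the spectral parameter~$h^{-2}$, a channel acts as a resistor, and its resistance is negative when its width is~$4h$.

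Several ingredients have precedents. Removing advection by a change of variables is the method of Kostianko and Zelik~\cite{KZ-RDA} in one space dimension, and a change of variables is also used in~\cite{IKX}. Inequality~\eqref{3.1} is a form of the strong cone condition; see~\cite{MPS,Rom,Zel}. Milton and Seppecher~\cite{MS} proved that planar networks with conductances of both signs realise all symmetric response matrices; we need a quantitative version of this fact. Retroreflecting boundaries for billiards are studied in~\cite{BKMP}, gaps created by decorating a graph in~\cite{SA}, and wall laws for rough boundaries in~\cite{JM}.

\medskip
Section~\ref{s2} contains preliminaries. In Section~\ref{s3}, we show that a resolvent estimate implies the existence of an inertial manifold. In Section~\ref{s4}, we derive that estimate and Theorems~A and~B from two propositions. The first of them concerns the Helmholtz equation and is proved in Section~\ref{s5}. The second provides the network of channels and is proved in the Appendix.

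\subsection*{Notation}
We write $\|\cdot\|$ for $L^2$ and Euclidean norms, $(\cdot,\cdot)$ for Hermitian products, and $\langle\cdot,\cdot\rangle$ for bilinear pairings. The transpose of a matrix~$W$ is~$W^t$. Throughout, $h>0$ is a small parameter and $L=\ln(1/h)$. The symbol~$o(1)$ refers to $h\to0$, and $O(h^\infty)$ means $O(h^m)$ for all~$m$. The letters~$C$ and~$c_1$ stand for positive constants that may change from line to line. Unless~$h$ has been fixed, they do not depend on it.

\section{Preliminaries}
\label{s2}
\subsection{Navier--Stokes system in an arbitrary domain}
Rescaling~$u$ and~$t$, we assume that $\nu=1$ and $\|f\|\le R$. All domains under consideration lie in a fixed disc, and velocity fields are extended by zero. Let~$H$ and~$V$ be the closures in~$L^2$ and~$H^1$ of the solenoidal fields in~$C_0^\infty(D)$, with $\|u\|_V=\|\nabla u\|$. Let~$A$ be the Stokes operator, and let $B(u,v)\in V^*$ be the functional defined by $(u\cdot\nabla)v$. The problem takes the form
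$$
\dot u+F(u)=0,\qquad F(u)=Au+B(u,u)-f,
$$
and is well posed in~$H$ with no assumption on~$\p D$; see~\cite{Tem}. For $g\in L^{4/3}(\R^2,\R^2)$, let $u_D(g)\in V$ be the solution of $Au=g$.

\begin{lemma}\label{l2.1}
There is~$C_R$, not depending on~$D$, such that the convex set $\BB=\{u_D(g):\|g\|_{L^{4/3}}\le C_R\}$ absorbs all balls of~$H$. Moreover, $\|A^{3/4}u\|$ is bounded on~$\BB$ uniformly in~$D$.
\end{lemma}

\begin{proof}
We argue on Galerkin approximations. After some time, which we take as zero, the energy inequality bounds~$u$ in $L^\infty(0,1;H)\cap L^2(0,1;V)$, and hence~$\dot u$ in $L^2(0,1;V^*)$. The differentiated equation gives
$$
\p_t\|\dot u\|^2+\|\dot u\|_V^2\le C\|u\|_V^2\|\dot u\|^2.
$$
Multiplying by~$t^2$ and using $\|\dot u\|^2\le\|\dot u\|_V\|\dot u\|_{V^*}$, we bound $\|\dot u(1)\|$, and then $\|u\|_V^2=(f-\dot u,u)$ at $t=1$. Thus $f-\dot u-(u\cdot\nabla)u$ is bounded in~$L^{4/3}$. The last claim follows by duality from the embeddings $D(A^{1/4})=[H,V]_{1/2}\subset H^{1/2}(\R^2)\subset L^4$.
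\end{proof}

In particular, $\BB$ is compact in~$V$, and there is a global attractor $\aA\subset\BB$.

\subsection{The space of domains}
\label{s2.2}
Any domain is exhausted by domains with analytic boundary, so the latter are dense in~$\mathfrak D$. To check the Baire property, let~$\mathfrak G_j$ be open dense sets, and let $[K_0,U_0]\ne\varnothing$. Choose inductively non-empty sets $[K_j,U_j]\subset\mathfrak G_j$ such that $K_j$ is the closure of a domain containing~$K_{j-1}$, the set~$U_j$ is bounded, and $\overline U_j\subset U_{j-1}$. Then $\bigcup_jK_j$ is a domain that belongs to every $[K_j,U_j]$.

\section{Abstract results on inertial manifolds}
\label{s3}
\subsection{Invariant graphs for monotone equations}
Given $\lambda>0$, let~$P$ be the spectral projection of~$A$ for $(0,\lambda)$, and let $J=I-2P$.

\begin{proposition}\label{p3.1}
Let $\WW\subset V$ be non-empty, and let $\FF:\WW\to V^*$ be a Lipschitz mapping such that
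\begin{equation}\label{3.1}
\langle \FF(w_1)-\FF(w_2)-\lambda z,Jz\rangle\ge c_1\|z\|_V^2,\qquad z=w_1-w_2.
\end{equation}
Then~$\FF$ has an extension to~$V$ for which the equation $\dot w+\FF(w)=0$ is well posed in~$H$ and has an invariant set $\NN\subset V$ with the following properties. It is the graph of a $1$-Lipschitz function $PH\to(I-P)H$, and the topologies of~$H$ and~$V$ coincide on it. Any solution stays within $Ce^{-\lambda t}$ of a solution on~$\NN$, where~$C$ is bounded on bounded sets of initial data.
\end{proposition}

\begin{proof}
{\it Step~1: Extension}. By~\eqref{3.1}, the mapping $I-tA^{-1}J(\FF-\lambda)$ is a strict contraction in the norm of~$V$ for small $t>0$. Kirszbraun's theorem extends it to~$V$ with the same constant. This gives a Lipschitz extension of~$\FF$ satisfying~\eqref{3.1} with another~$c_1$. Since~$P$ has finite rank, $\FF+C$ is strongly monotone for large~$C$, and well-posedness follows.

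\smallskip
{\it Step~2: The graph}. In a Hilbert space, the sum of a maximal monotone operator and a Lipschitz strongly monotone one has a Lipschitz inverse defined everywhere~\cite{Bre}. Consider~$J\p_t$ as an operator from $L^2(\R_-;V)$ to its dual, with the condition $Py(0)=0$. It is monotone, since $\int\langle J\dot y,y\rangle dt=\frac12\|y(0)\|^2$. It is maximal, since $J\p_t+A$ can be inverted mode by mode. Hence, for any $p\in PH$, the equation
$$
J\dot y+J\bigl(e^{\lambda t}\FF(p+e^{-\lambda t}y)-\lambda y\bigr)=0
$$
has a unique solution in its domain. Equivalently, there is a unique solution~$w$ on~$\R_-$ with $Pw(0)=p$ and $e^{\lambda t}w\in L^2(\R_-;V)$. The set~$\NN$ of the points~$w(0)$ is invariant. For the difference~$z$ of two such solutions, $e^{2\lambda t}(Jz,z)$ is non-increasing and vanishes at~$-\infty$. Therefore $\|(I-P)z\|\le\|Pz\|$.

\smallskip
{\it Step~3: Regularity}. Along a solution on~$\NN$, for almost every~$t$ we have $\|\FF(w)\|=\|\dot w\|\le\sqrt2\,\|P\FF(w)\|\le C(1+\|w\|_V)$. At such points, \eqref{3.1} with $w_2=0$ gives $\|w\|_V\le C(1+\|w\|)$. A second application of~\eqref{3.1} gives $\|w_1-w_2\|_V^2\le C\|w_1-w_2\|$ on bounded sets. By density, this holds on all bounded parts of~$\NN$.

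\smallskip
{\it Step~4: Tracking}. Given a solution~$w$ on~$\R_+$, take a smooth function~$\pi(t)$ equal to~$0$ for $t\le0$ and to~$1$ for $t\ge1$. The argument of Step~2 on the whole line gives a solution $\pi w+e^{-\lambda t}y$ with $y\in L^2(\R;V)$ and $\dot y\in L^2(\R;V^*)$. It lies on~$\NN$, and $\sup_t\|y(t)\|\le C(1+\|w(0)\|)$.
\end{proof}

\subsection{A resolvent criterion}
From now on, $\lambda=h^{-2}$ and $\DD=h(A-\lambda)$. We introduce the norms
$$
\|v\|_h^2=\|v\|^2+h^2\|\nabla v\|^2,\qquad
\|r\|_*=\inf_{r=r_1+r_2}\bigl(\|r_1\|_{L^\infty}+h^{-1/2}\|r_2\|_{L^4}\bigr).
$$
Ladyzhenskaya's inequality, and a splitting of~$r$ at the frequency~$h^{-1}$, give
\begin{equation}\label{3.2}
h\,|\langle B(r,v)+B(v,r),v'\rangle|\le C\|r\|_*\|v\|_h\|v'\|_h,\qquad
\|r\|_*\le CL^{1/2}\|r\|_{H^1}.
\end{equation}
Let~$\EE$ be a finite-dimensional space of real solenoidal fields in $C_0^\infty(\R^2)$. We set $\EE_M=\{a\in\EE:\|a\|_{L^\infty}\le M\}$ and fix a bounded linear operator $\RR:L^2\to\EE$.

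\begin{condition}\label{H}
The following properties hold with constants $M,C_*\ge2$ and $\varrho>0$.
\begin{description}
\item[\it Resolvent estimate.] For $a\in\EE_M$, $\omega\in\R$, and complex $v\in D(A)$, we have
\begin{equation}\label{3.3}
\|v\|\le C_*\|\DD v+hB(a,v)-i\omega v\|.
\end{equation}
\item[\it Approximation.] For $u\in\BB$, we have $\RR u\in\EE_{M-2}$ and $\|u-\RR u\|_*\le\varrho$.
\end{description}
\end{condition}

Pairing with~$v$ and taking real and imaginary parts, we see that~\eqref{3.3} holds in any domain when $|\omega|\ge2M+1$.

\begin{theorem}\label{t3.3}
There are $\varrho=\varrho(M,C_*)>0$ and $h_0=h_0(M,C_*,R,\RR)>0$ such that, if Condition~\ref{H} holds with this~$\varrho$ for some $h\le h_0$, then problem~\eqref{1.1},~\eqref{1.2} has an inertial manifold.
\end{theorem}

It is essential that~$\varrho$ does not depend on~$\EE$ or~$\RR$.

\begin{proof}
Let~$\Pi_0$ and~$\Pi$ be the spectral projections of~$A$ for $(0,\lambda/2)$ and $[\lambda/2,2\lambda]$, and let $[v]^2=((1+|\DD|)v,v)$. Then
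\begin{equation}\label{3.4}
\|v\|_h^2\le2[v]^2,\qquad \|(I-\Pi)v\|_h^2\le5h[v]^2.
\end{equation}

{\it Step~1: A Lyapunov form}. The constants in this step depend only on~$M$ and~$C_*$. Consider $\DD_a=\DD+h\Pi B(a,\cdot)$ on~$\Pi H$, and note that $\|\DD_a-\DD\|\le2M$. For $v\in\Pi H$, the vector $v'=-(\DD-i\omega)^{-1}(I-\Pi)hB(a,v)$ satisfies $\|v'\|_h\le Ch\|v\|$. Applying~\eqref{3.3} to $v+v'$, we get $\|(\DD_a-i\omega)^{-1}\|\le2C_*$.

Let~$P_\pm$ be the spectral projections of~$\DD_a$ for the right and left half-planes, and let $\mathcal K(t)=\pm e^{-t\DD_a}P_\pm$ for $\pm t>0$. The Fourier transform of~$\mathcal K$ is $(\DD_a+i\omega)^{-1}$, and the resolvent identity gives $\|(\DD_a+i\omega)^{-1}v\|\le C\|(\DD+i\omega)^{-1}v\|$. By Plancherel's theorem, the symmetric operator
$$
G_a=J+4(1+2M)\int_\R\mathop{\rm sgn}(t)\,\mathcal K(t)^*\mathcal K(t)\,dt
$$
is bounded uniformly in~$h$, and so are its derivatives in~$a$. Since $\|P_+v\|^2+\|P_-v\|^2\ge\frac12\|v\|^2$, we have
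\begin{equation}\label{3.5}
(\DD_av,G_av)\ge[v]^2\quad\mbox{for real $v\in\Pi H$}.
\end{equation}
Applying this to the eigenvectors of~$G_a$, we obtain $\|G_a^{-1}\|\le C$. Note that~$G_0$ is a function of~$\DD$ with sign~$J$. Define~$U_a$ by
$$
\p_tU_{ta}=\tfrac12U_{ta}G_{ta}^{-1}\p_tG_{ta},\qquad U_0=|G_0|^{1/2}.
$$
Then $U_a^*JU_a=G_a$, and $U_a^{\pm1}$ are bounded together with their derivatives. We extend~$U_a$ by~$I$ and~$G_a$ by~$J$ to $(I-\Pi)H$.

\smallskip
{\it Step~2: Change of variables}. Let $\pi:\EE\to\EE_M$ be a smooth compactly supported mapping equal to the identity on~$\EE_{M-1}$. Set
$$
a(u)=\pi(\RR\Pi_0u),\qquad \Phi(u)=U_{a(u)}u.
$$
Since $a(\Phi(u))=a(u)$, this is a diffeomorphism of both~$H$ and~$V$, and it is bi-Lipschitz on bounded sets. The function $w=\Phi(u)$ satisfies $\dot w+\FF(w)=0$, where $\FF(w)=\Phi'(u)F(u)$ is smooth from~$V$ to~$V^*$.

Let~$\WW_0$ be the closed convex hull of~$\Phi(\BB)$, which is compact in~$V$. If $w\in\WW_0$, then $u=\Phi^{-1}(w)$ differs from a point of~$\BB$ by an element of~$\Pi H$ of norm~$O(h^{3/2})$. Hence, for small~$h$,
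\begin{equation}\label{3.6}
\|u-a(u)\|_*\le2\varrho,\quad \|\Pi u\|\le Ch^{3/2},\quad \|(\Pi_0+\Pi)F(u)\|\le Ch^{-1/2}.
\end{equation}

\smallskip
{\it Step~3: Cone inequality}. Write $a=a(u)$ and $r=u-a$. We have
$$
h(F'(u)-\lambda)v=\DD v+hB(a,v)+hB(v,a)+h\bigl(B(r,v)+B(v,r)\bigr).
$$
The third term has norm $O(h)\|v\|$. It follows from~\eqref{3.2} and~\eqref{3.4}--\eqref{3.6} that
$$
h\langle(F'(u)-\lambda)v,G_av\rangle\ge\bigl(1-C(M,C_*)\varrho-o(1)\bigr)[v]^2\ge\tfrac12[v]^2,
$$
which fixes our choice of~$\varrho$. Now let $z=\Phi'(u)v=U_av+Kv$. Here $K=\Pi K\Pi_0$ and $\|K\|\le Ch^{3/2}$, and
$$
(\FF'(w)-\lambda)z=(U_a+K)(F'(u)-\lambda)v+\Phi''(u)(v,F(u)).
$$
By~\eqref{3.6}, the last term has norm at most $Ch^{-1/2}\|v\|$. Furthermore, $\|(\Pi_0+\Pi)(F'(u)-\lambda)v\|\le Ch^{-2}[v]$. Therefore
$$
h\langle(\FF'(w)-\lambda)z,Jz\rangle\ge\bigl(\tfrac12-Ch^{1/2}\bigr)[v]^2.
$$
Fix a small~$h$. By compactness, $\FF$ is Lipschitz and satisfies~\eqref{3.1} in a convex open neighbourhood $\WW\subset V$ of~$\WW_0$.

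\smallskip
{\it Step~4: The manifold}. Let~$\NN$ be given by Proposition~\ref{p3.1}. It contains~$\Phi(\aA)$, which consists of bounded complete trajectories in~$\WW$. The set
$$
\OO=\bigl\{u\in H:\textstyle\sup_{t\ge0}\dist(S_tu,\aA)<r_0\bigr\}
$$
is an open semi-invariant neighbourhood of~$\aA$. Since the two topologies agree on~$\NN$, we have $\NN\cap\Phi(\overline\OO)\subset\WW$ for small $r_0>0$. The extended equation thus coincides with the original one on this set, and $\MM=\Phi^{-1}(\NN)\cap\OO$ is semi-invariant under~$S_t$. Finally, a trajectory absorbed by~$\BB$ is tracked by a trajectory on~$\Phi^{-1}(\NN)$. The latter approaches~$\aA$ and so enters~$\MM$, after a time that is uniform on balls.
\end{proof}

\section{Application to generic domains}
\label{s4}
\subsection{Formulation of the main result}
\begin{theorem}\label{t4.1}
Let $\Omega\in\mathfrak D$ have an analytic boundary. For small~$h$, there are Lipschitz domains $D_h\supset\Omega$, contained in the $L^{-5}$-neighbourhood of~$\Omega$, with the following property. For any~$M$ there is $C_*=C_*(\Omega,M)$ such that, for any finite-dimensional space $\EE\subset C_0^\infty(\Omega)$ of solenoidal fields, inequality~\eqref{3.3} holds in~$D_h$ when $h\le h_1(\Omega,M,\EE)$.
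\end{theorem}

\begin{proof}[Proof of Theorems~A and~B]
By Section~\ref{s2.2}, it suffices to prove the following assertion. Given~$R$ and~$\Omega$, for small~$h$ the hypotheses of Theorem~\ref{t3.3} hold for all~$D$ in a neighbourhood of~$D_h$.

\smallskip
{\it Step~1: Approximation}. The fields $u_\Omega(g)$ with $\|g\|_{L^{4/3}}\le C_R$ form a compact set in $D(A_\Omega^{5/8})\subset C(\overline\Omega)$. Choose~$M$ so that they are bounded by $M-4$. This determines~$C_*$ and $\varrho=\varrho(M,2C_*)$, and we may assume that $\varrho\le1$. The eigenfunction expansions of these fields converge uniformly in~$x$ and~$g$. Cutting off stream functions, we approximate each eigenfunction uniformly by solenoidal fields in $C_0^\infty(\Omega)$. This gives~$\EE$ and~$\RR$ such that $\|u_\Omega(g)-\RR u_\Omega(g)\|_{L^\infty}\le\varrho/2$.

Let~$\Omega_\pm$ be the outer and inner parallel domains at distance~$L^{-4}$, and let $\Omega_-\subset D\subset\Omega_+$. The fields $u_D$, $u_\Omega$, and~$u_{\Omega_-}$ are orthogonal projections of~$u_{\Omega_+}$ for the Dirichlet product. Hence
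$$
\|\nabla(u_D-u_\Omega)\|^2\le4\|\nabla(u_{\Omega_+}-u_{\Omega_-})\|^2=8(E_--E_+),
$$
where~$E_\pm$ is the minimum of $\frac12\|\nabla u\|^2-\langle g,u\rangle$ in~$\Omega_\pm$. There is a diffeomorphism of~$\R^2$ that takes~$\Omega_+$ to~$\Omega_-$ and is $O(L^{-4})$-close to the identity in~$C^2$. The corresponding Piola transform changes~$u_{\Omega_+}$ by~$O(L^{-2})$ in $L^4(\R^2)$, and its Dirichlet integral by~$O(L^{-4})$. Thus $E_--E_+\le CL^{-2}$, and~\eqref{3.2} gives $\|u_D-u_\Omega\|_*\le CL^{-1/2}$. The approximation property follows for small~$h$.

\smallskip
{\it Step~2: Resolvent estimate}. Fix such an~$h$. Suppose that~\eqref{3.3} with the constant~$2C_*$ fails for some domains $D_j\to D_h$ and some $a_j,\omega_j,v_j$ with $\|v_j\|=1$. Then~$\omega_j$ and $\|v_j\|_{H^1}$ are bounded, and a subsequence of~$v_j$ converges weakly in~$H^1$ and strongly in~$L^2$. The limit is solenoidal and vanishes outside~$\overline D_h$. Since~$D_h$ is Lipschitz, it belongs to the space~$V$ for~$D_h$. Passing to the limit with compactly supported test fields, we contradict Theorem~\ref{t4.1}.
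\end{proof}

\subsection{Two auxiliary results}
\label{s4.2}
From now on, we measure lengths in units of~$h$, keeping the notation~$\Omega$ and~$D_h$ and writing~$a$ for $a(hx)$. Thus $\Gamma=\p\Omega$ has length of order~$h^{-1}$ and curvature~$O(h)$. Let~$s$ be the arc length, $y$~the signed distance to~$\Gamma$ (positive in~$\Omega$), and $\ttt,\nn$ the unit tangent and outer normal, so that $\p_\nn=-\p_y$. We write $D_s=-i\p_s$, denote its eigenvalues by~$\tau$, and set $\|u\|_\circ=h^{1/2}\|u\|$ for functions of two variables. An equation is called {\it flat\/} when~$\Delta$ is replaced by $\p_s^2+\p_y^2$.

Increasing~$M$, we may assume that $a\in\EE_M$ and $|\omega|\le M$. Constants~$C_M$ depend only on~$\Omega$ and~$M$, while the rate in~$o(1)$ may also depend on~$\EE$. We use the parameters
$$
\e=L^{-m_1},\qquad \delta=h^b,\qquad \kappa=\delta^{m_0},\qquad y_0=\kappa^6L^2.
$$
The absolute constants~$m_0$ and~$m_1$ are chosen in Sections~\ref{s4.3} and~\ref{s6.4}. After that, we take $b>0$ so small that each of the finitely many factors~$\delta^{-C}$ below is less than~$h^{-1/100}$.

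Let~$\HH$ be the space of trigonometric polynomials on~$\Gamma$ with frequencies $|\tau|\le1+4\delta^2$. We identify it with the space of functions on a uniform grid on each component of~$\Gamma$. Let~$\chi$ be an even cut-off function equal to~$1$ for $|\tau|\le1+2\delta^2$ and to~$0$ for $|\tau|\ge1+3\delta^2$. Set
$$
\zeta(\tau)=\bigl((1-\tau^2)^2+\delta^4\bigr)^{1/4},\qquad Z=(\zeta^{1/2}\chi)(D_s).
$$
We consider the following scalar problem for $u\in H^2(\Omega)$ and $\xi,\eta\in\HH$:
\begin{equation}\label{4.1}
(\Delta+1+ih\omega+h\,a\cdot\nabla)u=hf,\qquad \p_\nn u|_\Gamma=Z\xi,\qquad Z(u|_\Gamma)=\eta.
\end{equation}
Here and below, $f$ is a scalar function unrelated to the force in~\eqref{1.1}.

\begin{proposition}\label{p4.2}
For any $m_1\ge1$, there are a partition of~$\Gamma$ into arcs of length at most~$\e/h$, called patches, and a real symmetric operator~$N$ in~$\HH$, block-diagonal with respect to the patches and with $\|N\|\le CL$, such that the following holds for any~$M$ and~$\EE$ when~$h$ is small. Problem~\eqref{4.1} with the condition $\eta-N\xi=\eta_0$ has a unique solution. If $\|f\|_\circ+\|\eta_0\|\le1$, then
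\begin{equation}\label{4.2}
h^{1/2}\|u\|_{H^2(\Omega)}+\|\xi\|+\delta^{1/2}\|u\|_{H^2(0<y<1)}\le C_M,
\end{equation}
and the part of~$u|_\Gamma$ with $|\tau|>1+3\delta^2$ has norm~$O(h^{1/3})$.
\end{proposition}

The second result realises~$N$ by no-slip walls. We call the components of $\R^2\setminus D_h$ {\it solids\/}. A {\it stream function\/} is a function in $H^2_{\rm loc}(\R^2)$ that is constant on each solid. It is {\it clamped\/} if all these constants are zero. Let
$$
Q(\psi,\varphi)=\int(\Delta\psi\,\Delta\varphi-\nabla\psi\cdot\nabla\varphi)\,dx,
$$
and let~$Q_\Omega$ be the same integral over~$\Omega$. We fix four cut-off functions with values in $[0,1]$, the first two of which are even:
\begin{itemize}
\item $\chi_0(\tau)=1$ for $|\tau|\le2$ and $\chi_0(\tau)=0$ for $|\tau|\ge3$;
\item $\chi_1(\tau)=0$ for $|\tau|\le\frac32$ and $\chi_1(\tau)=1$ for $|\tau|\ge2$;
\item $\chi_2(y)=1$ for $y\le\frac14$ and $\chi_2(y)=0$ for $y\ge\frac12$;
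\item $\chi_3(y)=0$ for $y\le y_0$ and $\chi_3(y)=1$ for $y\ge2y_0$.
\end{itemize}
The values on the solids will be described by {\it data\/} $X=(c,\sigma,\xi,w)$. Here~$\sigma$ is a trigonometric polynomial on~$\Gamma$ with $|\tau|\le4$, $\xi\in\HH$, and~$w$ is a finite-dimensional vector. The entry~$c$ consists of one constant for each component of~$\Gamma$. We extend it linearly to a smooth function that is locally constant in a collar of width of order~$h^{-1}$. Set
\begin{gather*}
\gamma_0=\chi_0(D_s)\sigma,\qquad \gamma_1=-Z\xi,\qquad \LL_0X=c+\chi_2(y)(\gamma_0+y\gamma_1),\\
|X|=\|\sigma\|+\|\xi\|+\|w\|,\qquad |X|_\kappa=\kappa\|\sigma\|+\|\xi\|+\|w\|,\\
\mathsf b(X,X^*)=\langle(\chi_1(D_s)-\kappa)\sigma,\sigma^*\rangle+\langle N\xi,\xi^*\rangle+\langle\mathsf Jw,w^*\rangle,
\end{gather*}
where~$\mathsf J$ is a real symmetric involution and~$X^*$ is a second set of data.

\begin{proposition}\label{p4.3}
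If~$m_1$ is large enough, then there are a Lipschitz domain $D_h\supset\Omega$ within distance $h^{-1}L^{-5}$ of~$\Omega$, an involution~$\mathsf J$, and a linear mapping~$\LL$ from data to stream functions with the following properties.

\smallskip
{\bf Decomposition.} Any stream function has the form $\LL X+\psi'$ with a clamped~$\psi'$, and $\LL X=\LL_0X$ for $y\ge y_0$.

\smallskip
{\bf Response.} For any $X,X^*$ and any clamped~$\psi'$, we have
\begin{align}
Q(\LL X,\LL X^*)&=Q_\Omega(\LL_0X,\LL_0X^*)+\mathsf b(X,X^*)+O(h)|X|\,|X^*|,\label{4.3}\\
Q(\LL X,\psi')&=Q_\Omega(\LL_0X,\chi_3\psi')+O(\kappa^2)|X|\,\|\psi'\|_{H^2(y<1/2)}.\label{4.4}
\end{align}

{\bf Small stored energy.} We have
\begin{equation}\label{4.5}
h^{1/2}\|\nabla\LL X\|_{H^1(y<1/2)}=o(1)|X|_\kappa.
\end{equation}

{\bf Coercivity.} If a clamped function~$\psi'$ vanishes for $y\ge1$, then $\|\psi'\|_{H^2}^2\le CQ(\psi',\bar\psi')$. On clamped functions, multiplication by~$\chi_3$ is bounded in $H^2(y<\frac12)$ uniformly in~$h$.
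\end{proposition}

\subsection{Proof of Theorem~\ref{t4.1}}
\label{s4.3}
Let $v=\nabla^\bot\psi$, and let~$g$ be the field on the right-hand side of~\eqref{3.3}. In the new units, for any stream function~$\varphi$ we have
\begin{equation}\label{4.6}
Q(\psi,\varphi)=h\int\tilde g\cdot\nabla^\bot\varphi\,dx,\qquad \tilde g=g+i\omega v-(a\cdot\nabla)v.
\end{equation}
Write $\psi=\LL X+\psi'$, and set $\tilde\psi=\LL_0X+\chi_3\psi'$ and
$$
\sE=h^{1/2}\|v\|_{H^1}+\|g\|_\circ,\qquad \sY=|X|+\|\psi'\|_{H^2(y<1/2)}.
$$
We have to prove that $\sE\le C_M\|g\|_\circ$. In this subsection, the exponents in~$\delta^{-C}$ do not depend on~$m_0$.

\smallskip
{\it Step~1: Reduced equation}. We say that $\varphi\in H^2(\Omega)$ has data~$X^*$ if $\varphi'=\varphi-\LL_0X^*$ belongs to~$H_0^2(\Omega)$, and we then set $[\varphi]=|X^*|+\|\varphi-c^*\|_{H^3(0<y<1/4)}$. Let us substitute $\LL X^*+\varphi'$ into~\eqref{4.6} and use~\eqref{4.3}--\eqref{4.5}. A function bounded in~$H^3$ has $H^2$ norm $O(y_0^{1/2})=O(\kappa^2)$ in the strip $0<y<2y_0$. Hence
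\begin{equation}\label{4.7}
Q_\Omega(\tilde\psi,\varphi)+\mathsf b(X,X^*)=h\int_\Omega\tilde g\cdot\nabla^\bot\varphi\,dx+O(\kappa^2)\sY[\varphi]+o(1)\sE|X^*|_\kappa.
\end{equation}
Taking $\varphi=0$ and an arbitrary~$w^*$, we obtain
\begin{equation}\label{4.8}
\|w\|\le C\kappa^2\sY+o(1)\sE.
\end{equation}

In the next two steps, we use test functions that solve flat equations and decay like~$e^{-\delta y}$. We cut them off at $y=\delta^{-2}$. Replacing~$Q_\Omega$ by its flat version then costs at most $h^{1/3}(\sE+\sY)$ times their $H^2$ norm, and the flat version is equal to
\begin{equation}\label{4.9}
\int(\tilde\psi-c)\,\Delta(\Delta+1)\varphi\,ds\,dy+\langle Z\xi,\Delta\varphi\rangle-\langle\gamma_0,\p_\nn(\Delta+1)\varphi\rangle.
\end{equation}

\smallskip
{\it Step~2: The clamped part}. Let us test~\eqref{4.6} with $\pi(y)^4\bar\psi'$, where $\pi=1$ for $y\le\frac12$ and $\pi=0$ for $y\ge1$. Coercivity and~\eqref{4.4} give the Caccioppoli inequality
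$$
\|\psi'\|_{H^2(y<1/2)}\le C\bigl(|X|+\sE+\|\psi'\|_{L^2(1/2<y<1)}\bigr).
$$
To estimate the last term, take~$f$ supported in $\frac12<y<1$ with $\|f\|=1$, and solve the flat equation $\Delta(\Delta+1)\varphi=f$ mode by mode. For $|\tau|\le1+\delta^2$, take the solution vanishing for $y\ge1$. It has data of norm $O(\delta^{-1/2})$, since $\zeta^{1/2}\chi\ge\delta^{1/2}$ on these modes. For $|\tau|>1+\delta^2$, take the decaying solution with zero Cauchy data at $y=0$. It exists because $Q(\varphi,\bar\varphi)\ge(1-\tau^{-2})\|\Delta\varphi\|^2$ for such modes. Altogether $\|\varphi\|_{H^4}\le\delta^{-C}$, and~\eqref{4.7} and~\eqref{4.9} bound $\int\psi'f$. We conclude that
\begin{equation}\label{4.10}
\sY\le\delta^{-C}(|X|+\sE+\kappa^2\sY).
\end{equation}

\smallskip
{\it Step~3: Estimate for~$\sigma$}. For $|\tau|>1+\delta^2$, set $m=\sqrt{\tau^2-1}\ge\delta$ and take the function with Fourier coefficients
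$$
\hat\varphi=\chi_0(\tau)\hat\sigma^*\,\frac{|\tau|e^{-my}-me^{-|\tau|y}}{|\tau|-m}.
$$
It has data $(0,\sigma^*,0,0)$. By~\eqref{4.9}, the left-hand side of~\eqref{4.7} is the sum of $\langle Z\xi,\Delta\varphi\rangle$ and a pairing of~$\sigma$ and~$\sigma^*$ with the multiplier
$$
m|\tau|(m+|\tau|)\chi_0^2+\chi_1-\kappa\ge\delta/2.
$$

If~$\sigma^*$ has frequencies $|\tau|\le1+\delta^2$, let~$\varphi$ be the harmonic function in~$\Omega$ equal to $\sigma^*+c^*$ on~$\Gamma$. We choose~$c^*$ so that its flux through each component of~$\Gamma$ is zero. The Dirichlet-to-Neumann operator of a smooth planar domain differs from~$|D_s|$ by a smoothing operator~\cite{Edw,GPPS}. In our units, this means that $\p_\nn\varphi=|D_s|\sigma^*+r$, where $\|r\|\le Ch\|\sigma^*\|$ and the part of~$r$ with $|\tau|\ge\frac12$ is $O(h^\infty)\|\sigma^*\|$ in all Sobolev norms. Up to a negligible correction, $\varphi$ thus has data with $\xi^*=Z^{-1}\p_\nn\varphi$. The left-hand side of~\eqref{4.7} is
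$$
-\langle\sigma,(|D_s|+\kappa)\sigma^*\rangle-\langle\gamma_0,r\rangle+\langle N\xi,\xi^*\rangle.
$$
If $\|(|D_s|+\kappa)\sigma^*\|=1$, then $|X^*|_\kappa\le C\delta^{-1/2}$ and $[\varphi]+\|\nabla\varphi\|\le C\kappa^{-1}$.

The two families of test functions give $\|\sigma\|\le\delta^{-C}(\|\xi\|+\sE+\kappa\sY)$. Together with~\eqref{4.8} and~\eqref{4.10}, this yields $\sY\le\delta^{-C_0}(\|\xi\|+\sE+\kappa\sY)$ with an absolute constant $C_0\ge1$. Choosing $m_0=C_0+1$, we obtain
\begin{equation}\label{4.11}
\kappa\sY\le2\delta(\|\xi\|+\sE).
\end{equation}

\smallskip
{\it Step~4: Estimate for the vorticity}. Let $\|f\|_\circ+\|\eta_0\|\le1$, with~$f$ supported in $y\ge\frac12$, and let $(\varphi,\xi^*,\eta^*)$ be the solution given by Proposition~\ref{p4.2}. By elliptic regularity, all Sobolev norms of~$\varphi$ in $0<y<\frac14$ are~$O(\delta^{-1/2})$. By interpolation, the part of~$\varphi|_\Gamma$ with $|\tau|>1+3\delta^2$ is~$O(h^{1/8})$ in~$H^4$. Up to a correction of this size, $\varphi$ has data with $\|\sigma^*\|\le C_M\delta^{-1/2}$, $\chi_1(D_s)\sigma^*=0$, and $|X^*|_\kappa\le C_M$. Integration by parts gives
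\begin{gather*}
Q_\Omega(\tilde\psi,\varphi)=\int_\Omega\Delta\tilde\psi\,(\Delta+1)\varphi\,dx-\langle\xi,\eta^*\rangle,\\
h\int_\Omega(\tilde g-g)\cdot\nabla^\bot\varphi\,dx=-h\int_\Omega\Delta\tilde\psi\,(i\omega+a\cdot\nabla)\varphi\,dx+O(h^{1/3})(\sE+\sY).
\end{gather*}
In the second relation, we used that~$a$ vanishes near~$\Gamma$ and $\nabla a=O(h)$. It follows from~\eqref{4.7} that
$$
\Bigl|h\int\Delta\psi\,f\,dx-\langle\xi,\eta_0\rangle\Bigr|\le C_M\|g\|_\circ+O(\delta^{-1/2})\kappa\sY+o(1)\sE.
$$
Taking the supremum over $f,\eta_0$ and using~\eqref{4.11}, we get
$$
h^{1/2}\|\Delta\psi\|_{L^2(y>1/2)}+\|\xi\|\le C_M\|g\|_\circ+o(1)\sE.
$$
By~\eqref{4.5}, \eqref{4.8}, and~\eqref{4.11}, we have $h^{1/2}\|\Delta\psi\|_{L^2(y<1/2)}=o(1)(\|\xi\|+\sE)$. Finally, the real part of~\eqref{4.6} with $\varphi=\bar\psi$ gives $\|v\|^2\le\|\Delta\psi\|^2+h\|g\|\,\|v\|$. Since $\|\nabla v\|=\|\Delta\psi\|$, we arrive at $\sE\le C_M\|g\|_\circ+o(1)\sE$. This proves the theorem.\qed

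\section{A boundary condition for the Helmholtz equation}
\label{s5}
In this section, we prove Proposition~\ref{p4.2}. For a solution of~\eqref{4.1}, we set
$$
\alpha_\pm=\eta\mp i\xi,\qquad \tilde f=h^{-1}(\Delta+1)u,\qquad \tn u=\|u\|_\circ+\|f\|_\circ+\|\xi\|+\|\eta\|.
$$
The vectors~$\alpha_+$ and~$\alpha_-$ are the outgoing and incoming amplitudes.

\subsection{Flux identity}
\begin{lemma}\label{l5.1}
If $\tn u\le1$, then $h^{1/2}\|u\|_{H^2}\le C_M$, and $u=U+O(h^{1/3})$ in $H^2(0<y<\delta^{-1})$. Here~$U$ solves the flat equation $(\Delta+1)U=0$, has frequencies $|\tau|\le1+3\delta^2$, and satisfies $\p_\nn U=Z\xi$ and $\|\zeta^{1/2}(D_s)U\|\le C$ on~$\Gamma$.
\end{lemma}

\begin{proof}
The first claim is the local elliptic estimate for the Neumann problem. It implies that~$u$ satisfies the flat equation in $0<y<\delta^{-2}$ with an error $O(h^{1/2}\delta^{-2})$ in~$L^2$. For $|\tau|\le1+\delta^2$, let~$U$ have the Cauchy data of~$u$, and apply Duhamel's formula. For the other modes, let $\hat U=m^{-1}e^{-my}\widehat{Z\xi}$, where $m=\sqrt{\tau^2-1}\ge\delta$, and apply the energy estimate with the weight~$e^{-\delta y/2}$ to $u-U$. The last bound holds since $\chi=1$ in the first case and $\zeta\le Cm$ in the second.
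\end{proof}

A function $\theta(x,k)$ of the original position~$x$ and a direction $k\in S^1$ is called {\it tame\/} if each of its derivatives is bounded near~$\overline\Omega$ by a power of~$L$. We extend it in~$k$ by homogeneity of degree zero and multiply it by a radial cut-off equal to~$1$ near~$S^1$. The operator $\Op(\theta)=\theta(hx,-i\nabla)$ acts on functions extended by zero. We also define
$$
\theta_\pm(s,\tau)=\theta\bigl(hx(s),\,\tau\ttt\pm\zeta(\tau)\chi(\tau)\nn\bigr),\qquad |\tau|\le1+3\delta^2.
$$
The frequencies of the grid form a circle. On the remaining arc of this circle, we continue~$\theta_+$ and~$\theta_-$ by the same smooth convex interpolation. We use the same notation for the operators $\theta_\pm(s,D_s)$ in~$\HH$.

Each derivative in~$s$ gains a factor~$h$, and each derivative in~$\tau$ loses at most~$\delta^{-2}$, up to powers of~$L$. The usual calculus~\cite{Zwo} therefore applies. Products and adjoints correspond to products and conjugates of symbols up to~$O(h^{1/2})$, and bounds for symbols pass to operators up to~$O(h^{1/4})$.

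\begin{lemma}\label{l5.2}
Let~$u$ and~$u'$ solve~\eqref{4.1}, possibly with different $a$ and~$\omega$, and let $\tn u,\tn{u'}\le1$. Then, for any tame~$\theta$,
\begin{multline}\label{5.1}
(\theta_+\alpha_+,\alpha_+')-(\theta_-\alpha_-,\alpha_-')=4h(\Op(k\cdot\nabla_x\theta)u,u')\\
-2ih(\Op(\theta)\tilde f,u')+2ih(\Op(\theta)u,\tilde f')+O(\delta^{1/2}).
\end{multline}
\end{lemma}

\begin{proof}
Let $z=\Op(\theta)u$ and $y_1=\delta^{-1/2}$. Up to~$O(h^\infty)$, we may truncate the kernel of~$\Op(\theta)$ at distance~$y_1/2$ from the diagonal. In the region $y>y_1$, we then have
$$
(\Delta+1)z=h\Op(\theta)\tilde f+2ih\Op(k\cdot\nabla_x\theta)u+h^2\Op(\Delta_x\theta)u.
$$
By Lemma~\ref{l5.1}, the strip $y<y_1$ contributes~$O(h^{1/4})$ to the volume terms in~\eqref{5.1}. By Green's formula, their sum is $-2i\,\mathsf W+O(h^{1/4})$, where
$$
\mathsf W=\int_{y=y_1}(\p_\nn z\,\bar u'-z\,\p_\nn\bar u')\,ds.
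$$
Near this curve, we pass to flat coordinates, freeze~$\theta$ at $y=0$, and replace $u,u'$ by $U,U'$. The error is~$O(h^{1/4})$. With $m^2=1-\tau^2$, we have
$$
\hat U(y+t)=\cos(mt)\,\hat U(y)+m^{-1}\sin(mt)\,\p_y\hat U(y).
$$
Hence~$z$ becomes $\theta_0U+\theta_1\p_\nn U$. The symbols $\theta_j(s,\tau)$ are smooth and bounded by powers of~$L$ for $|\tau|\le1+3\delta^2$, and for $|\tau|\le1$ they satisfy $\theta_0\pm im\theta_1=\theta(hx(s),\tau\ttt\pm m\nn)$. Since $\p_\nn^2U=-m^2U$, up to~$O(h^{1/4})$ we get
$$
\mathsf W=(\theta_0\p_\nn U,U')-(\theta_0U,\p_\nn U')-(\theta_1m^2U,U')-(\theta_1\p_\nn U,\p_\nn U').
$$
The derivative of this expression in~$y$ contains only commutators of~$\theta_j$ with~$D_s^2$, so we may evaluate it at $y=0$. We have $|m^2/\zeta-\zeta|\le C\delta$ on the frequencies of~$U$, and $\zeta\le C\delta$ on those for which $\chi\ne1$. Lemma~\ref{l5.1} thus gives
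$$
\mathsf W=(\theta_0\xi,\eta')-(\theta_0\eta,\xi')-(\zeta\theta_1\eta,\eta')-(\zeta\theta_1\xi,\xi')+O(\delta L^C).
$$
Up to $O(\delta L^C)$, we may replace~$\theta_0$ by $\frac12(\theta_++\theta_-)$ and $\zeta\theta_1$ by $\frac1{2i}(\theta_+-\theta_-)$. Then $-2i\,\mathsf W$ becomes the left-hand side of~\eqref{5.1}.
\end{proof}

Let $\beta(x,k)=\omega+a(x)\cdot k$. If we cut~$u$ off in the strip $y<1$, we obtain a function on~$\R^2$ whose image under $\Delta+1$ is $O(h^{1/3})\tn u$ in the norm $\|\cdot\|_\circ$. Hence~$u$ is concentrated at $|k|=1$, and $\tilde f=f-i\Op(\beta)u+o(1)\tn u$ in that norm. We draw three consequences from~\eqref{5.1}.

First, take $u'=u$ and $\theta=e^{(2M+1)x\cdot k}$. The volume terms not containing~$f$ have the symbol $4(k\cdot\nabla_x\theta-\beta\theta)\ge4\theta$. G\aa rding's inequality gives
\begin{equation}\label{5.2}
\tn u\le C_M(\|f\|_\circ+\|\alpha_+\|+\|\alpha_-\|).
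\end{equation}

Second, consider the free problem, in which $a$, $\omega$, and~$f$ vanish. Green's formula gives $\|\alpha_+\|=\|\alpha_-\|$. By~\eqref{5.2} and the Fredholm alternative, any~$\alpha_-$ determines a unique solution, and $\alpha_+=T\alpha_-$ with a unitary matrix~$T$. Complex conjugation exchanges~$\alpha_+$ and~$\alpha_-$, so that $\overline T=T^{-1}$ and $T^t=T$. If~$\theta$ is tame and $k\cdot\nabla_x\theta=0$ in~$\Omega$, then
\begin{equation}\label{5.3}
\theta_+T=T\theta_-+O(\delta^{1/2}).
\end{equation}

Third, let~$\theta$ be independent of~$h$ and satisfy $2k\cdot\nabla_x\theta=\beta\theta$. Taking for~$u'$ an arbitrary free solution, we obtain
\begin{equation}\label{5.4}
\|\theta_+\alpha_+-T\theta_-\alpha_-\|\le C\sup|\theta|\,\|f\|_\circ+o(1)\tn u.
\end{equation}

\subsection{Proof of Proposition~\ref{p4.2}}
We describe the geometry in the original units. A {\it chord\/} is an oriented segment with endpoints on~$\Gamma$ and interior in~$\Omega$. Chords carry the measure $ds\,d\tau$, where~$s$ is the initial point and $\tau=k\cdot\ttt$. Locally, this is the standard measure on oriented lines.

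\smallskip
{\it Step~1: Routes}. Any two points of~$\Gamma$ can be joined by a chain of chords transversal to~$\Gamma$. Indeed, by Sard's theorem every point is an endpoint of such a chord, and this chord survives small displacements of the point. The classes of points that can be joined are therefore open, and so they are unions of components of~$\Gamma$. If there were more than one class, a shortest segment between different classes would be a chord normal to~$\Gamma$, which is a contradiction.

Fix $P_*\in\Gamma$. By compactness, finitely many points~$P_i$ divide~$\Gamma$ into closed arcs with the following property. Every point~$x$ of an arc is joined to~$P_*$ by a chain of transversal chords whose other vertices depend only on the arc. We call it the {\it route\/} of~$x$. Since~$\Gamma$ is analytic, we can move the points slightly so that no~$P_j$ lies on the tangent at another point~$P_i$. These choices do not depend on~$h$. We subdivide the arcs into patches of length between~$\e/2$ and~$\e$.

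\smallskip
{\it Step~2: Structure of~$T$}. Divide~$S^1$ into an even number of equal arcs of length about~$\e$. Two chords belong to the same {\it class\/}~$\cc$ if they have the same initial patch, final patch, and arc of directions. Let $\cc'\ne\cc$ be the class of reversed chords.

A line is {\it exceptional\/} if it is tangent to~$\Gamma$, contains an endpoint of a patch, or has a direction separating two arcs of~$S^1$. These lines form $O(\e^{-1})$ curves of bounded length in the space of lines. Choose a cut-off function on that space, invariant under reversal, which vanishes within distance~$\e^4$ of these curves and equals~$1$ beyond~$2\e^4$. It differs from~$1$ on a set of chords of measure~$O(\e^3)$. Restrict it to the chords of~$\cc$, continue it slightly beyond their endpoints, and cut it off there. The lines involved meet~$\Gamma$ at angles at least~$c_1\e^4$, so that we obtain a tame symbol~$\theta^\cc$ with $k\cdot\nabla_x\theta^\cc=0$ in~$\Omega$. Define~$\tilde\theta^\cc$ in the same way with~$\e^4/2$ in place of~$\e^4$. Then $\tilde\theta^\cc_\pm=1$ on the support of~$\theta^\cc_\pm$.

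Select one class~$\cc$ from each pair $\{\cc,\cc'\}$. Let~$A_\cc$ be the self-adjoint part of~$\theta_-^\cc$, compressed to the initial patch. Let the columns of~$W_\cc$ be its orthonormal eigenvectors with eigenvalues at least~$\frac12$. Since $2t^2-t\le1_{[1/2,1]}(t)$ on $[0,1]$, their number is at least
$$
(1-O(h^{1/4}))\mathop{\rm Tr}(2A_\cc^2-A_\cc)=\frac1{2\pi h}\Bigl(\iint\bigl(2(\theta_-^\cc)^2-\theta_-^\cc\bigr)ds\,d\tau+O(h^{1/4})\Bigr).
$$
We have $\tilde\theta_-^\cc W_\cc=W_\cc+O(h^{1/2})$. Set $W_{\cc'}=\overline{TW_\cc}$, so that also $TW_{\cc'}=\overline{W_\cc}$. By~\eqref{5.3}, we have $\tilde\theta_-^{\cc'}W_{\cc'}=W_{\cc'}+O(\delta^{1/2})$. The symbols of different classes have disjoint supports. Hence all these matrices are mutually orthogonal, and supported in single patches, up to~$O(\delta^{1/2})$. There are at most~$L^C$ of them. Restricting them to their patches and orthonormalising in each patch, we make both properties exact at the cost of~$o(1)$ in the operator norm.

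Complete them, patch by patch, to a unitary matrix~$W$, and denote the added columns by~$W_0$. The total measure of chords is~$2|\Gamma|$, and $\dim\HH=(1+O(\delta^2))|\Gamma|/(\pi h)$. Thus~$W_0$ has $O(\e^3/h)$ columns. Up to~$o(1)$, the matrix $W^tTW$ exchanges the blocks~$\cc$ and~$\cc'$ and acts on the block~$0$ as a symmetric unitary matrix~$T_0$. (We take for~$T_0$ the unitary factor in the polar decomposition of $W_0^tTW_0$.)

\smallskip
{\it Step~3: Definition of~$N$}. We call the columns of~$W$ {\it terminals\/}. Corresponding columns of~$W_\cc$ and~$W_{\cc'}$ form a {\it link\/}. Put $p=W^*\alpha_-$ and $q=W^t\alpha_+$.

For every terminal of~$W_0$, take the route of a point of its patch. For each chord of the route, reserve one link between the patches containing its ends. There are at least $c_1\e^2/h$ links between any two such patches, while only $O(\e^3/h)$ are needed in total. Hence all the reserved links can be chosen distinct. We define a relation $p=\Sigma q$ as follows.
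\begin{itemize}
\item $\Sigma$ exchanges each terminal of~$W_0$ with the first terminal of its route, and the last terminal of each link with the first terminal of the next one.
\item On the last terminals of the routes, all of which lie in the patch of~$P_*$, it acts as~$-T_0^{-1}$.
\item On the two terminals of an unreserved link, it acts as~$+1$ and~$-1$.
\end{itemize}
The matrix $S=W\Sigma W^t$ is symmetric, unitary, and block-diagonal with respect to the patches. Each block therefore has a real orthonormal eigenbasis. Move the eigenvalues by~$O(L^{-1})$ along the unit circle so that they are at distance at least~$L^{-1}$ from~$1$. The resulting matrix has the form $S_1=(N+i)(N-i)^{-1}$, where~$N$ is real, symmetric, and block-diagonal, and $\|N\|\le CL$. The condition $\eta-N\xi=\eta_0$ reads $\alpha_--S_1\alpha_+=(I-S_1)\eta_0$. Thus $p\simeq\Sigma q$. Here and below, $\simeq$ denotes equality of vectors up to an error of norm
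$$
C_M(\|f\|_\circ+\|\eta_0\|)+o(1)\tn u.
$$

\smallskip
{\it Step~4: Choice of a gauge}. The function
$$
\phi(x,k)=\frac\omega2\,x\cdot k+\frac12\int_{-\infty}^0a(x+tk)\cdot k\,dt
$$
satisfies $2k\cdot\nabla_x\phi=\beta$ and is bounded by~$C_M$ near~$\overline\Omega$. Let $e_i:S^1\to[0,1]$ be smooth, equal to~$1$ near the directions $\pm(P_j-P_i)$, $j\ne i$, and equal to~$0$ near the directions tangent at~$P_i$. Points have zero $H^{1/2}$ capacity, so that $\|e_i\|_{H^{1/2}}$ can be made arbitrarily small. Set
$$
\theta=\exp\Bigl(\phi(x,k)-\sum_i\phi(P_i,k)(1-e_i(k))\,\pi\bigl((x-P_i)\cdot k^\bot\bigr)\Bigr),
$$
where~$\pi$ is a cut-off function with $\pi(0)=1$. If its support is small, then the terms of the sum have disjoint supports. They are constant along lines, so that~\eqref{5.4} applies. Moreover, $|\ln\theta|\le C_M$ and $\theta(P_i,k)=\exp(e_i(k)\phi(P_i,k))$.

Let~$G$ be a function on~$\Gamma$ with $|\ln G|\le C_M$ that is Lipschitz on each arc between the points~$P_i$, uniformly in~$h$. We claim that the functions~$e_i$ can be chosen so that, for small~$h$,
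\begin{equation}\label{5.5}
\mathop{\rm Re}(\theta_\pm G\alpha,\alpha)\ge C_M^{-1}\|\alpha\|^2,\qquad\alpha\in\HH.
\end{equation}
Indeed, it suffices to make the commutator $[\theta_\pm,G^{1/2}]$ small. Up to~$o(1)$, it is a sum of contributions of the jumps. Near~$P_i$, the operator~$\theta_\pm$ is, up to~$o(1)$, the convolution with the Fourier coefficients~$t_m$ of $\theta_\pm(P_i,\cdot)$. The commutator of this convolution with the indicator function of a half-line has Hilbert--Schmidt norm $(\sum|m|\,|t_m|^2)^{1/2}$. This is at most $C(M,\EE)\|e_i\|_{H^{1/2}}$, because~$e_i$ vanishes in a fixed neighbourhood of the tangent directions. The claim follows.

\smallskip
{\it Step~5: Conclusion}. On the support of~$\tilde\theta_\pm^\cc$, the symbol~$\theta_\pm$ is constant up to~$O(\e)$. Hence, up to~$o(1)$, the matrices $W^*\theta_-W$ and $W^t\theta_+\overline W$ are block-diagonal and are scalar on each block~$\cc$. Let~$\Theta_-$ and~$\Theta_+$ be their blocks with index~$0$. Inequality~\eqref{5.4} gives, jointly for all~$\cc$,
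\begin{equation}\label{5.6}
q_{\cc'}\simeq g_\cc\,p_\cc,\qquad \Theta_+q_0\simeq T_0\Theta_-p_0.
\end{equation}
Here $g_\cc=\exp(-\frac12\int\beta)$, and the integral is taken along a chord of~$\cc$.

For the unreserved links, we obtain $(1+g_\cc g_{\cc'})p\simeq0$, so that all their amplitudes are $\simeq0$. Let $p_*,q_*$ be the amplitudes at the last terminals of the routes. Following the routes in both directions, we find
$$
q_*\simeq G_+q_0,\qquad p_*\simeq-T_0^{-1}q_*,\qquad p_0\simeq G_-p_*.
$$
The matrices~$G_\pm$ are products of a bounded number of factors~$g_\cc$. Up to~$O(\e)$, they multiply each terminal by the value in its patch of a function of the type considered in Step~4. By~\eqref{5.6},
$$
\bigl(\Theta_+G_+^{-1}+T_0\Theta_-G_-T_0^{-1}\bigr)q_*\simeq0.
$$
In view of~\eqref{5.5}, both operators in the brackets have real part at least~$C_M^{-1}$. Hence $q_*\simeq0$, and then $p\simeq0$ and $q\simeq0$. Inequality~\eqref{5.2} now gives $\tn u\le C_M(\|f\|_\circ+\|\eta_0\|)$. Existence follows from the Fredholm alternative, and the remaining estimates follow from Lemma~\ref{l5.1}.\qed

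\section{Appendix}
\label{s6}
Here we prove Proposition~\ref{p4.3}. Lengths are measured in units of~$h$, and the construction is carried out separately behind each component of~$\Gamma$. The exponents of~$L$ and~$\rho$ in this section are absolute constants.

\subsection{Planar circuits}
\label{s6.1}
Consider a cyclically ordered family of {\it wires\/}, each carrying a variable. A {\it circuit\/} is obtained by three operations: inserting a new wire between two neighbours, terminating a wire, and adding to the energy a term $r(x-x')^2$, where $r\in\R$ and $x,x'$ are carried by neighbours. A {\it round\/} consists of a bounded number of steps, in each of which operations are performed simultaneously at different places. We denote by~$\mathsf K$ the sum of $|x-x'|^2$ over all steps and all pairs of neighbours.

\begin{lemma}\label{l6.1}
Let $x=(x_i)$ be the variables of the incoming wires. Suppose that the quadratic forms
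$$
\mathsf q_l(x',x)=\sum_{m=l}^n\sum_ir_{i,m}(x_i'-x_{i+m})^2,\qquad 1\le l\le n,
$$
have norms at most $\rho\ge1$. Then there is a circuit with~$O(n)$ rounds and coefficients~$O(\rho)$ whose variables are linearly parametrised by~$x$ and two vectors $\mu,e$, and whose energy is $\mathsf q_1(x,x)+2\langle\mu,e\rangle$. The outgoing wires carry $x+Ee$, where $\|E\|\le C$. For any constant~$c$, we have
\begin{equation}\label{6.1}
\mathsf K\le C\rho^2n\bigl(\|x-c\|^2+\|\mu\|^2+\|e\|^2\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Between neighbours $x,x'$ insert~$z_0$, insert~$z$ between~$z_0$ and~$x'$, and terminate~$z_0$. Any two of these four wires are neighbours at some moment. We can thus add any quadratic form in their variables that is invariant under the addition of constants. We choose
$$
2(z_0-z)\bigl(z-tx-(1-t)x'\bigr).
$$
The two factors serve as new coordinates, which we call the {\it multiplier\/} and the {\it defect\/}. In this way, we insert a wire carrying $tx+(1-t)x'$ up to a defect. In particular, we can copy a wire. We can also transpose two neighbours: insert $z=(x+x')/2$, insert $2z-x$ and $2z-x'$ on its left and right, and terminate $x,z,x'$.

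In round~$0$, we place a copy to the right of each wire. In round $m\in[1,n]$, the copy of~$x_i$ has~$x_{i+m}$ on its right. We add the term with the coefficient~$r_{i,m}$ and transpose the two wires. At the end, we terminate the copies.

Let $\mu_l,e_l$ be the multipliers and defects of round~$l$. At the beginning of round~$m$, the copies and originals carry $(x,x)+\sum_{l<m}E_le_l$, where $\|E_l\|\le C$. When the energy is expanded, the coefficient of each term containing a defect is given by one of the forms~$\mathsf q_l$. Hence the energy is $\mathsf q_1(x,x)+2\sum_l\langle\mu_l',e_l\rangle$, where $\mu_l'-\mu_l$ is a linear function of~$x$ and the defects, and
$$
\|\mu_l'-\mu_l\|\le C\rho\Bigl(\|x-c\|+\sum_j\|e_j\|\Bigr).
$$
It remains to set $\mu=n^{-1/2}(\mu_l')$ and $e=n^{1/2}(e_l)$ and to note that $\sum_j\|e_j\|\le C\|e\|$.
\end{proof}

\subsection{Channels as resistors}
\label{s6.2}
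We now turn wires into solids running away from~$\Omega$, with a channel between any two neighbours. An insertion is a fork of a channel, and a termination is a confluence. In a straight channel of width $t<2\pi$, there is a unique solution of $\Delta(\Delta+1)\psi=0$ that depends only on the transverse variable and matches the constants $x,x'$ to first order on the walls. We call it the {\it parallel flow\/}. A direct calculation shows that its energy~$Q$ per unit length is
\begin{equation}\label{6.2}
\mathsf r(t)(x-x')^2,\qquad \mathsf r(t)=\bigl(2\tan(t/2)-t\bigr)^{-1}.
\end{equation}
The function~$\mathsf r$ is continuous, with $\mathsf r(\pi)=0$, and $\mathsf r(4)<0<\mathsf r(4)+\mathsf r(1)$.

\begin{lemma}\label{l6.2}
Suppose that a circuit has at most~$\rho$ wires per unit length of~$\Gamma$, that neighbours are at a bounded distance, and that $|r|\le\rho$, where $L\le\rho\le h^{-1}$. Then it can be realised by a system of polygonal channels, of depth~$\rho^C$ per round, in the following sense. The solids are the wires and some islands, whose values are linearly parametrised by those of the wires and a vector~$w'$. To any values there corresponds, linearly, a stream function~$\psi$ such that:
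\begin{itemize}
\item $\psi$ is the parallel flow near the entrance of each incoming channel;
\item $Q(\psi,\psi)$ is the energy of the circuit plus $\sum_j\pm(w_j')^2$;
\item $\|\nabla\psi\|_{H^1}^2\le\rho^C(\mathsf K+\|w'\|^2)$;
\item $Q(\psi,\psi')=O(h^\infty)(\mathsf K^{1/2}+\|w'\|)\|\psi'\|_{H^2}$ for clamped~$\psi'$ supported in the channels.
\end{itemize}
The number~$\rho$ may depend on the round, in which case the third estimate holds round by round.
\end{lemma}

\begin{proof}
{\it Step~1: Layout}. Draw the channels as polygonal lines whose segments have lengths, angles, and (when disjoint) mutual distances at least~$\rho^{-C}$. At each step of the circuit, let each channel cross two otherwise empty squares of side~$L^3$. To make room, we push the other lines aside, treating one channel at a time in each stretch of length~$10L^3$. This takes depth~$\rho^C$. Thicken the lines to a width~$\rho^{-C'}$ so small that each segment contains a straight channel at least~$L^2$ times longer than its width.

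In each square, we place a {\it tuner\/}. The channel widens to a small absolute width~$t_0$, runs straight for a length~$L^2$, and splits into two branches around an island. The branches then rejoin, and the channel runs straight for a length~$L^2$ and narrows again. One branch passes lengthwise through an $\ell\times4$ rectangle, and the other through an $\ell\times t$ rectangle. Here~$\ell$ is a large absolute constant, and $t\in[1,4]$ is adjustable.

\smallskip
{\it Step~2: Coercivity}. Let~$\psi'$ be clamped. In a rectangle of width at most~$4$ with transverse coordinate~$x_2$, the one-dimensional Poincar\'e inequalities give
$$
\|\p_2^2\psi'\|^2\ge\tfrac{\pi^2}4\|\p_2\psi'\|^2,\qquad 2\|\p_1\p_2\psi'\|^2\ge\tfrac{\pi^2}8\|\p_1\psi'\|^2.
$$
In the first of them, we used that~$\p_2\psi'$ vanishes on the walls and has zero mean. Any other point of the channels lies within distance~$Cr$ of a solid disc of some radius $r\le t_0$. Therefore
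\begin{equation}\label{6.3}
\|\nabla\psi'\|^2\le(8/\pi^2+Ct_0^2)\|\Delta\psi'\|^2.
\end{equation}
For small~$t_0$, the constant is less than~$1$, and~$Q$ is uniformly coercive in~$H^2$ on clamped functions.

\smallskip
{\it Step~3: Locality}. Cut every long straight channel in the middle. This divides the system into pieces, each of which touches two or three solids. On each piece, solve $\Delta(\Delta+1)\psi=0$ with the given values on the solids and the Cauchy data of parallel flows on the cuts. By coercivity, the solution exists, and its gradient is bounded in~$H^1$ by~$\rho^C$ times the differences of the values. In a straight channel, its difference from the parallel flow is a clamped solution. The energy estimate with an exponential weight shows that this difference gains a factor~$e^{-c_1L^2}$ near the cut. This proves the last of the four assertions. The energy of a piece is invariant under the addition of constants, so it is exactly a sum of terms $r(x-x')^2$ over pairs of adjacent solids, with $|r|\le\rho^C$.

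\smallskip
{\it Step~4: Tuning}. The energy of the piece containing an island with value~$z$ is
$$
r_1(x-z)^2+r_2(z-x')^2+r_3(x-x')^2.
$$
A trial function made of parallel flows fails to solve the equation only in a region of bounded area. By coercivity, $r_1=\ell\,\mathsf r(4)+O(1)$, $r_2=\ell\,\mathsf r(t)+O(1)$, and $r_3=O(L^2)$. These coefficients are continuous in~$t$. For large~$\ell$, we have $r_1\le-1$, while $r_1+r_2$ has opposite signs at $t=1$ and $t=4$. Completing the square in~$z$, we write the energy as
$$
\pm(w')^2+r(x-x')^2,\qquad r=r_1+r_3-\frac{r_1^2}{r_1+r_2}.
$$
By the intermediate value theorem, $r$ takes every value with $|r|\ge CL^2$. For such a value, $|r_1+r_2|\ge c_1/|r|$, so that $|z-x|\le C|r|(|x-x'|+|w'|)$. Two tuners in series thus give any required total coefficient of size~$\rho^C$ for a channel, at the cost of a factor~$\rho^C$ in the estimates.
\end{proof}

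\subsection{A cell problem}
\label{s6.3}
The channels will open into~$\Omega$ between the teeth of a fine comb. The next lemma shows that the values on the teeth control both components of the effective velocity.

\begin{lemma}\label{l6.3}
There is a closed set in $\{y<0\}\subset\R^2_{s,y}$, with smooth boundary and period~$1$ in~$s$, that has the following properties. It has two components (teeth) per period, which have disjoint projections to the $s$-axis and coincide with vertical strips at large depth. There are functions $\Xi_1,\Xi_2\in H^2_{\rm loc}$, constant on each tooth and biharmonic outside the teeth, such that $\Xi_1-s$ and $\Xi_2-y$ are periodic and decay exponentially as $y\to+\infty$. As $y\to-\infty$, both~$\Xi_1$ and~$\Xi_2$ converge exponentially to Poiseuille flows.
\end{lemma}

\begin{proof}
We start with the teeth $\{e^{y+1}\le\cos4\pi s\}$, whose boundaries are analytic. The Lax--Milgram theorem and the weighted energy estimate give two periodic biharmonic stream functions. The first, $\Xi$, takes the values~$0$ and~$1$ on alternate teeth, tends to Poiseuille flows at~$-\infty$, and behaves like $\alpha y+\alpha'$ at~$+\infty$. The second, $\Xi_0$, is clamped, decays at~$-\infty$, and behaves like $y^2+O(y)$ at~$+\infty$.

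We need to arrange that $\alpha\ne0$. Under a compactly supported normal displacement~$\mathsf v$ of the boundary, the variation~$\dot\Xi$ satisfies $\dot\Xi=0$ and $\p_\nn\dot\Xi=-\mathsf v\Delta\Xi$ on the teeth. Green's formula with~$\Xi_0$ gives
$$
2\dot\alpha=\int\mathsf v\,\Delta\Xi\,\Delta\Xi_0,
$$
where the integral is over the boundary in one period. The function~$\Delta\Xi$ is non-zero far down the boundary of each tooth. The bounded harmonic function~$\Delta\Xi_0$ tends to~$2$ at~$+\infty$, so it cannot vanish on the whole boundary. By analyticity, their product is not identically zero there. Hence $\alpha\ne0$ after an arbitrarily small deformation. This remains true when the teeth are straightened below a large depth.

We set $\Xi_2=(\Xi-\alpha')/\alpha$. To obtain~$\Xi_1$, solve the same problem for a function that increases by~$1$ over a period, and subtract a suitable combination of~$\Xi_2$ and~$1$.
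\end{proof}

\subsection{Proof of Proposition~\ref{p4.3}}
\label{s6.4}
{\it Step~1: The comb}. Choose $d\in[\kappa^6,2\kappa^6]$ so that the length of the component of~$\Gamma$ is a multiple of~$d$. Place the teeth, scaled by~$d$, in the strip $-2y_0<y<0$. A distortion of size $O(hL^2)$ in~$C^2$ makes the walls of their straight parts exactly parallel. Let~$s_j$ be the position of the $j$th tooth, and let $\pi_j(s)$ be a partition of unity at scale~$d$ with $\pi_j=1$ over that tooth. Set
$$
\Psi_j=c+\gamma_0(s_j)+\gamma_0'(s_j)\bigl(d\,\Xi_1(\tfrac sd,\tfrac yd)-s_j\bigr)+\gamma_1(s_j)\,d\,\Xi_2(\tfrac sd,\tfrac yd).
$$
We write the value on the $j$th tooth as the value of~$\Psi_j$ plus $d^2w_j^0$, which defines a vector~$w^0$.

For $|y|\le2y_0$, we define~$\LL X$ as $\sum_j\pi_j(\Psi_j+d^2w_j^0)$, glued by cut-off functions to~$\LL_0X$ for $y\ge y_0$ and to the parallel flows for $y\le-y_0$. By Taylor's formula and Lemma~\ref{l6.3}, in this strip and on the support of~$\pi_j$ we have
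\begin{equation}\label{6.4}
|\nabla^2(\LL X-\Psi_j)|+|\nabla\LL X|\le L^C\mathsf m_j,\qquad\sum_j\mathsf m_j^2\le Cd^{-1}|X|^2.
\end{equation}
Here~$\mathsf m_j$ is a local maximum of $|w^0|$ and of the moduli of $\gamma_0,\gamma_1$ and their first two derivatives. The second inequality holds because the frequencies of~$\gamma_0$ and~$\gamma_1$ are bounded. Let~$\mathsf q_0$ be the energy of~$\LL X$ in $-2y_0<y<y_0$ minus the energy of~$\LL_0X$ in $0<y<y_0$.

\smallskip
{\it Step~2: First stage of the circuit}. The teeth are the initial wires. Insert wires carrying the grid values of $c+\sigma$. At each grid point of~$\HH$, insert a pair of wires $x^+,x^-$, and set $\xi=x^+-x^-$. Consider the form
\begin{equation}\label{6.5}
-\mathsf q_0+\langle w^0,w^0\rangle+\langle\chi_1(D_s)\sigma,\sigma\rangle-\kappa\langle c+\sigma-x^-,c+\sigma-x^-\rangle,
\end{equation}
where~$x^-$ is read at the nearest grid point. It is a function of the variables of the wires, and it is invariant under the addition of constants because $\chi_0(0)=1$ and $\chi_1(0)=0$. It can therefore be written as $\sum r_{ij}(x_i-x_j)^2$. The coefficients are bounded by~$\delta^{-C}$. They are~$O(h^\infty)$ for wires at distance greater than~$\delta^{-3}$, since the multipliers involved are smooth at scale~$\delta^2$. We drop these terms and apply Lemma~\ref{l6.1} with $n,\rho\le\delta^{-C}$.

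\smallskip
{\it Step~3: Second stage}. Terminate all the outgoing wires except those corresponding to~$x^\pm$. There remain~$O(1)$ wires per unit length. We apply Lemma~\ref{l6.1} to them with the form $\langle N(x^+-x^-),x^+-x^-\rangle$ and $n=O(\e/h)$. Its hypothesis holds with $\rho=CL^2$. Indeed, restricting a matrix to a range of at most~$n$ consecutive diagonals multiplies its norm by at most $C\ln n$, the $L^1$ norm of the Dirichlet kernel. Moreover, any sum of consecutive entries in a row or column is~$O(\|N\|)$, since these entries cancel in pairs.

We realise both stages by Lemma~\ref{l6.2}. At the end, we join the two channels around each outgoing wire~$x^+$ to each other. All the outgoing wires~$x^-$ then merge into one solid, whose value we take for~$c$. This completes the definition of~$D_h$ and of the stream function~$\LL X$. The depth of the construction is at most $\delta^{-C}+L^C\e/h$.

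\smallskip
{\it Step~4: Coordinates}. Let $\mu,e$ collect the vectors of both stages. The merging condition expresses $x^--c$ as a bounded linear function of~$e$. Similarly, the differences entering the second stage are equal to~$\xi$ plus a bounded linear function of~$e$. Up to~$O(h^\infty)$, the sum of~$\mathsf q_0$ and the energy of the channels is therefore
$$
\langle(\chi_1(D_s)-\kappa)\sigma,\sigma\rangle+\langle N\xi,\xi\rangle+\langle w^0,w^0\rangle+\sum_j\pm(w_j')^2+2\langle\tilde\mu,e\rangle.
$$
Here $\tilde\mu-\mu$ is a linear function of $(\sigma,\xi,e)$ with norm at most $CL(\kappa\|\sigma\|+\|\xi\|+\|e\|)$. Set $w=(w^0,w',\tilde\mu,e)$. The data $X=(c,\sigma,\xi,w)$ are then coordinates on the space of values on the solids. This proves the decomposition property and~\eqref{4.3}.

By~\eqref{6.1} and Lemma~\ref{l6.2}, we have
$$
h^{1/2}\|\nabla\LL X\|_{H^1(y<1/2)}\le h^{1/2}\delta^{-C}|X|+L^C\e^{1/2}|X|_\kappa.
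$$
The exponents of~$L$ here and in the bound for the depth do not depend on~$m_1$. Taking~$m_1$ large, we obtain~\eqref{4.5} and the required inclusion for~$D_h$.

\smallskip
{\it Step~5: Clamped functions}. If a clamped function~$\psi'$ vanishes for $y\ge1$, then in the strip $0<y<1$ we have $\|\nabla\psi'\|^2\le(4/\pi^2+O(h))\|\nabla^2\psi'\|^2$. The gaps between the teeth are thin. Hence~\eqref{6.3} holds in the whole region $y<1$, which gives coercivity. Poincar\'e's inequality in the strip $|y|<2y_0$ shows that multiplication by~$\chi_3$ is uniformly bounded.

It remains to prove~\eqref{4.4}. Using cut-off functions in~$y$, split a clamped~$\psi'$ into~$\chi_3\psi'$, a part supported in $y\le-y_0$, and a part~$\psi''$ supported in $|y|\le2y_0$. The first part gives the main term of~\eqref{4.4}, and the second is negligible by Lemma~\ref{l6.2}. For the third, write $\psi''=\sum_j\pi_j\psi''$. By Poincar\'e's inequality, $\sum_j\|\pi_j\psi''\|_{H^2}^2\le L^C\|\psi'\|_{H^2(y<1/2)}^2$. Since~$\Psi_j$ is biharmonic in flat coordinates, the flat integral of $\Delta\Psi_j\,\Delta(\pi_j\psi'')$ vanishes. The metric differs from the flat one by $O(hy_0)$, while $|\nabla^2\Psi_j|\le C\mathsf m_j/d$. The support of~$\pi_j\psi''$ has area $O(d^2L^2)$. It thus follows from~\eqref{6.4} that
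$$
|Q(\LL X,\psi'')|\le L^Cd\sum_j\mathsf m_j\|\pi_j\psi''\|_{H^2}\le L^Cd^{1/2}|X|\,\|\psi'\|_{H^2(y<1/2)}.
$$
Since $L^Cd^{1/2}\le\kappa^2$, the proposition is proved.\qed

\end{document}
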